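\documentclass[1p]{elsarticle}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\def\d{{\rm d}}
\def\i{{\rm i}}
\def\e{{\rm e}}
\def\KL{{\rm KL}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Asym}{Asym}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\begin{document}
\begin{frontmatter}

\title{Kazhdan-Lusztig elements and connection probabilities\\ in the critical Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit multiple integral for the law of the link pattern around a cut in the critical random-cluster model on the square lattice, for every cluster weight $1\le q\le4$. It determines all finite connection probabilities, and in particular all spin correlations of the critical three-state and four-state Potts models. For three states these are shown to be polynomials in $1/\pi$ over $\QQ(\sqrt3)$. For four states they are rational polynomials in $\log2$, odd values of the Riemann zeta function and even values of the Dirichlet beta function.
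\end{abstract}

\end{frontmatter}

\section{Introduction}

We compute the probabilities of all finite connection events in the critical random-cluster model on the infinite square lattice, for $1\le q\le4$. The answer is phrased in the Kazhdan-Lusztig (KL) basis of the two-row representations of the Hecke algebra. We cut the lattice along a path of $m$ steps and record how the loops of the model pair the $2m$ loose ends. Up to powers of $\sqrt q$, the probabilities of these pairings are the coefficients, in the KL basis, of a vector whose components are explicit $m$-fold integrals.

The motivation comes from the integral formulas for KL elements of Di Francesco and Zinn-Justin \cite{DFZJ} and of de Gier, Lascoux and Sorrell \cite{GLS}. Those integrals exist for every value of the Hecke parameter, but they are known to give connection probabilities only for percolation, at the end of a half-infinite cylinder. One would like formulas which hold in the bulk and at other loop weights. Exact lattice values are known for the Ising model \cite{KO} and the uniform spanning tree \cite{KW}, both of which are free fermion models. For $1\le q\le4$ the recent preprints \cite{ADHLM,OpenAI} treat the scaling limit, which does not determine the values on the lattice. Even for percolation, the probability $11/16$ that diagonal neighbours are connected was obtained from a conjecture of Mitra and Nienhuis \cite{MN} and from simulation \cite{HBZD}.

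The closest earlier work concerns the XXZ spin chain. Multiple integrals for its correlation functions were found by Jimbo, Miki, Miwa and Nakayashiki \cite{JMMN,JM}, and were derived from the algebraic Bethe Ansatz by Kitanine, Maillet and Terras \cite{KMT}. Smirnov \cite{Smirnov} studied a quantum group invariant version of the density matrix, and computed it on up to eight sites. Short-range expectation values in other representations of the Temperley-Lieb algebra, including quantum Potts chains, are studied in \cite{FW,FKPV}.

Two difficulties separate these results from the random-cluster model. A connection event depends on arbitrarily distant edges, so that its infinite volume limit needs control. Moreover, spin correlations give only the scalar products of the unknown vector with link patterns, and the Gram matrix of link patterns is in general singular at $q=1,2,3$. We deal with the first difficulty by a probabilistic comparison of the sectors of the six-vertex model. For the second we insert an exponential factor into the Jimbo-Miwa integral, and prove that this projects it onto the span of the KL basis. The resulting formula has no poles in $q$.

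The evaluations have a simple arithmetic structure. For $q=3$ the integrals separate, and every correlation function is a polynomial in $1/\pi$. For $q=4$ we apply a factorisation theorem of Boos, Jimbo, Miwa, Smirnov and Takeyama \cite{BJMST}. As an example, the four-state correlation at distance two is a quadratic polynomial in $\log2$ and Catalan's constant.

\section{Link patterns in the random-cluster model}

Throughout we write
\[
q=4\cos^2\gamma,\qquad 0\le\gamma\le\frac\pi3,\qquad t=\e^{\i\gamma},\qquad p=\frac\pi\gamma,\qquad [x]=\frac{\sin\gamma x}{\sin\gamma},
\]
so that $[2]=\sqrt q$. At $q=4$ we put $[x]=x$.

\subsection{Kazhdan-Lusztig basis}

A link pattern $\alpha$ is a noncrossing matching of $1,\ldots,2m$. The Temperley-Lieb generator $e_r$ joins $r$ to $r+1$ and joins their former partners to each other. If $r$ and $r+1$ were already joined, it multiplies $\alpha$ by $[2]$. Every link pattern can be reached from any other in this way. Let $\ell(\alpha,\alpha')$ be the number of loops formed by gluing two link patterns.

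Let $a=\{a_1<\cdots<a_m\}\subset\{1,\ldots,2m\}$. If $a$ contains exactly one end of each arc of $\alpha$, and $k$ of these are right ends, we put
\[
\KL_\alpha(a)=t^{k-m/2},\qquad \overline{\KL}_\alpha(a)=t^{m/2-k}.
\]
Otherwise both are zero. The vectors $\KL_\alpha$ form the KL basis in its usual realisation inside $(\mathbb{C}^2)^{\otimes2m}$, see \cite{FK}. We use four standard facts.

\begin{enumerate}
\item[(K1)] The generator $e_r$ kills the sets containing both or neither of $r,r+1$, and acts by the matrix $\left(\begin{smallmatrix}t^{-1}&1\\1&t\end{smallmatrix}\right)$ on each pair of sets which differ by the replacement of $r$ with $r+1$. On the $\KL_\alpha$ this is the action on link patterns. The same holds for $\overline{\KL}_\alpha$ with $t$ inverted.

\item[(K2)] We have $\sum_a\KL_\alpha(a)\KL_{\alpha'}(a)=[2]^{\ell(\alpha,\alpha')}$. This Gram matrix is invertible if $t$ is not a root of unity \cite{DGG}.

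\item[(K3)] When $a$ is restricted to the sets of left ends of link patterns, the matrix $t^{m/2}\KL_\alpha(a)$ is unitriangular. Hence, for every $t$, the coefficients of $\psi=\sum_\alpha g_\alpha\KL_\alpha$ are linear combinations of the $t^{m/2}\psi_a$ over $\ZZ[t]$.

\item[(K4)] If $t$ is not a root of unity, then $\psi$ lies in the span of the $\KL_\alpha$ if and only if, for every set $b$ of size $m-1$,
\begin{equation}\label{singlet}
\sum_{r\notin b}c_r\,\psi_{b\cup\{r\}}=0,\qquad c_r=(-t)^{2|b\cap[1,r]|-r}.
\end{equation}
\end{enumerate}
For (K4), note that each $\KL_\alpha$ satisfies \eqref{singlet}, the two ends of the arc missed by $b$ giving opposite terms. The left hand side of \eqref{singlet} is a Chevalley generator of $U_{-t}(\mathfrak{sl}_2)$ acting on the zero weight space. It maps onto the next weight space, so the dimension of its kernel is the number of link patterns.

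\subsection{Loops and cuts}

Fix an anisotropy $0<u\le\frac12$. At each vertex of $\ZZ^2$ we place one of two tiles. The first joins the west edge to the north edge and the south edge to the east edge, and has weight $[1-u]$. The second joins west to south and north to east, and has weight $[u]$. Each loop has weight $[2]$.

Colour the faces as a chessboard. The black faces are the vertices of a second square lattice, and an edge of this lattice is open if its tile does not separate its ends. We obtain the critical random-cluster model, with edge weights $\sqrt q\,([u]/[1-u])^{\pm1}$ in the two directions \cite{BKW,Grimmett}. The usual isotropic model is $u=\frac12$.

For $1\le q\le4$ the free and wired infinite volume measures coincide, and neither they nor their duals have an infinite cluster, see \cite{DST} and \cite[Theorem 1.1]{DLM}. We denote this measure by $\PP$. It is mixing, and all its loops are finite. By a \emph{finite connection event} we mean an event determined by the states of finitely many edges and by the partition of finitely many vertices into clusters. For integer $q$, every correlation function of the critical Potts model is a rational linear combination of probabilities of such events \cite{Grimmett}.

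A \emph{cut} is a path of $m$ steps from face to face, each step going east or south. The $j$th step severs an edge of $\ZZ^2$ into two legs. The leg on the south-west side is numbered $m+1-j$, and the other is numbered $m+j$. We attach spectral parameters to steps and legs by
\begin{equation}\label{spectral}
\xi_j=\begin{cases}0&\text{for an east step},\\ \i\gamma u&\text{for a south step},\end{cases}
\qquad z_{m+1-j}=\xi_j-\frac{\i\gamma}2,\qquad z_{m+j}=\xi_j+\frac{\i\gamma}2.
\end{equation}
The loops pair the legs into a random link pattern $\alpha$. Let $\ell(\alpha)$ be the number of loops that meet the cut, that is, the number of loops formed when each leg $r$ is rejoined to $2m+1-r$. Our aim is to compute
\[
g_\alpha=[2]^{-\ell(\alpha)}\,\PP(\alpha).
\]

\section{Integral formulas}

For $q<4$ define the wave functions
\begin{equation}\label{phi}
\phi_r(w)=\frac{\prod_{j<r}\sinh(z_j-w+\frac{\i\gamma}2)\ \prod_{j>r}\sinh(w-z_j+\frac{\i\gamma}2)}{\prod_{k=1}^m\sinh(w-\xi_k)},\qquad 1\le r\le2m.
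\end{equation}
By \eqref{spectral} the denominator cancels, leaving $m-1$ factors. We integrate against
\begin{equation}\label{mu}
\d\mu=\frac1{(2\i\gamma)^m}\prod_{k<l}\frac{\sinh p(\xi_k-\xi_l)\ \sinh p(w_l-w_k)}{\sinh(\xi_k-\xi_l)\ \sinh(w_k-w_l+\i\gamma)}\ \prod_{k,l=1}^m\frac1{\sinh p(w_k-\xi_l)}\ \d w_1\cdots\d w_m .
\end{equation}
Let $C_-$ and $C_+=C_-+\i\gamma$ be horizontal lines, oriented from left to right, with all $\xi_k$ strictly between them. In integrals indexed by $a$, the variable $w_i$ runs over $C_-$ if $a_i\le m$ and over $C_+$ if $a_i>m$. We put
\begin{equation}\label{psi}
I_a=\int\prod_{i=1}^m\phi_{a_i}(w_i)\ \d\mu,\qquad
\psi_a=\int\prod_{i=1}^m\e^{2w_i-\xi_i-z_{a_i}}\phi_{a_i}(w_i)\ \d\mu .
\end{equation}
The singularities of \eqref{mu} at $\xi_k=\xi_l$ and at $w_l=w_k+\i\gamma$ are removable, and the factors coupling two $w$'s are holomorphic for $|{\rm Im}(w_k-w_l)|\le\gamma$. Both integrands are $O(\exp(-(p-2)\sum_i|{\rm Re}\,w_i|))$. Thus the integrals converge, do not depend on the choice of $C_-$, and are holomorphic in the $\xi_k$.

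\begin{theorem}\label{th:main}
Let $1\le q<4$ and $0<u\le\frac12$. For every cut and every set $a$,
\begin{equation}\label{main}
\sum_\alpha g_\alpha\,\KL_\alpha(a)=\psi_a .
\end{equation}
For $q=4$ the same holds with $\psi_a$ replaced by its limit as $\gamma\to0$.
\end{theorem}

\begin{remark}
By {\rm(K3)}, equation \eqref{main} determines every $\PP(\alpha)$, also when $t$ is a root of unity. The integrals of \cite{DFZJ,GLS} contain a Vandermonde and a $t$-Vandermonde determinant in the integration variables. In \eqref{mu} the $t$-Vandermonde has moved to the denominator, and the Vandermonde is taken in the dual variables $\e^{2pw_k}$.
\end{remark}

We illustrate the theorem before proving it.

\begin{example}\label{ex:diag}
Two east steps join diagonal neighbours $x,y$ of the random-cluster lattice. These are disconnected exactly when $\alpha=\{14,23\}$, so that $\PP(x\leftrightarrow y)=1-q\,t^{-1}\psi_{\{3,4\}}$. If $p$ is an integer, then
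\begin{equation}\label{laurent}
\frac{\sinh p(w_2-w_1)}{\sinh(w_1-w_2+\i\gamma)}=\sum_jt^j\e^{j(w_1-w_2)},\qquad j=1-p,\,3-p,\ldots,p-1 .
\end{equation}
Put $M_k=k/\sin(k\gamma/2)$ and $M_0=2/\gamma$, so that $\int_\RR\e^{kx}\cosh^{-2}(px)\,\d x=\pi M_k/p^2$. We find
\[
\PP(x\leftrightarrow y)=1-\frac q{16p}\sum_jt^j\,(M_{3+j}-t^{-1}M_{1+j})(M_{3-j}-tM_{1-j}).
\]
For $q=1,2,3$ this equals
\[
\frac{11}{16},\qquad\frac2\pi,\qquad\frac13+\frac{\sqrt3}{2\pi}.
\]
The first two values agree with \cite{HBZD} and \cite{KO}.
\end{example}

\subsection{The six-vertex model}

Give each edge of $\ZZ^2$ the state $1$ (an arrow pointing north or east) or $2$. Put $h(x)=\sinh(\i\gamma-x)$, and in the basis $11,12,21,22$ let
\[
R(\xi)=\frac1{h(\xi)}\begin{pmatrix}h(\xi)&0&0&0\\0&\sinh\xi&h(0)&0\\0&h(0)&\sinh\xi&0\\0&0&0&h(\xi)\end{pmatrix}.
\]
This is the $R$-matrix of \cite{KMT} with $\eta=\i(\pi-\gamma)$. At $\xi=\i\gamma u$ its weights are proportional to $[1-u],[u],1$. Let $T_{\epsilon\epsilon'}(\xi)$ be the monodromy matrix of a row of even length $N$, whose horizontal line enters in state $\epsilon'$ and leaves in state $\epsilon$.

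The transfer matrices $T_{11}(\xi)+T_{22}(\xi)$ commute, and they preserve the sector with $n$ vertical edges in state $2$. Transposition replaces $\xi$ by $\i\gamma-\xi$, up to a scalar. Hence the Perron-Frobenius vector $\Psi$ of this sector at $\xi=\i\gamma u$ is both a left and a right eigenvector for every $\xi$. Take $\Psi$ of norm one, call its eigenvalue $\tau(\xi)$, and define
\begin{equation}\label{DNn}
D_a^{N,n}=\frac{\langle\Psi|T_{\epsilon_1\epsilon'_1}(\xi_1)\cdots T_{\epsilon_m\epsilon'_m}(\xi_m)|\Psi\rangle}{\tau(\xi_1)\cdots\tau(\xi_m)},
\end{equation}
where $\epsilon_j=1$ if and only if $m+1-j\in a$, and $\epsilon_j'=2$ if and only if $m+j\in a$.

A row with $\xi=0$ is a shift, and opening its horizontal line severs a vertical edge. So \eqref{DNn} is the normalised partition function of the infinite cylinder with our cut, in which $a$ is the set of legs whose arrow points into the cut.

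\begin{prop}\label{pr:loops}
Let $1\le q<4$. If $N\to\infty$ and $n/N\to\frac12$, then $D_a^{N,n}$ tends to a limit $D_a$ which does not depend on the sequence. For every link pattern $\alpha'$,
\begin{equation}\label{pairing}
\sum_a\overline{\KL}_{\alpha'}(a)\prod_{i=1}^m\e^{z_{a_i}-\xi_i}\ D_a=\sum_\alpha g_\alpha\,[2]^{\ell(\alpha,\alpha')}.
\end{equation}
\end{prop}

\begin{prop}\label{pr:bethe}
If $1\le q<4$ and $u<\frac12$, then $D_a=I_a$.
\end{prop}

The proofs are given in \ref{ap:loops} and \ref{ap:bethe}. The integral $I_a$ is that of \cite{JM,KMT}, and the algebra in \ref{ap:bethe} follows \cite{KMT}. What we add there are the estimates needed for rows with positive weights.

\subsection{Expansion of $\psi$ into KL elements}

The next two lemmas show that the exponential factor in \eqref{psi} moves the integral into the span of the KL basis without changing its scalar products with that basis. The first follows a familiar mechanism for hypergeometric integrals, compare \cite{TV}: the Chevalley generator turns the integrand into a total difference.

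\begin{lemma}\label{le:singlet}
The vector $\psi$ satisfies \eqref{singlet}.
\end{lemma}

\begin{proof}
For $0\le r\le2m$, let $\Phi_r(w)$ be given by \eqref{phi} with the first product extended to $j\le r$. Up to conventions these are the wave functions of \cite{GLS}. We have
\begin{equation}\label{gap}
\i\sin\gamma\ \e^{w-z_r}\phi_r(w)=t^{1/2}\Phi_{r-1}(w)+t^{-1/2}\Phi_r(w).
\end{equation}
Fix $b$, and let $U_r$ be $c_r\e^{-\sum\xi_k}$ times the following integral against $\d\mu$. Each $j\in b$ has a variable $w$ with the factor $\e^{2w-z_j}\phi_j(w)$ and its usual contour. One more variable $v$, with the factor $\e^v\Phi_r(v)$, is placed directly after the variables of $b\cap[1,r]$. It runs over $C_-$ if $r\le m$ and over $C_+$ if $r\ge m$. The two choices for $r=m$ agree, because $\Phi_m(v)=\pm\prod_k\sinh(v-\xi_k)$ cancels the poles between the lines.

If $r\notin b$, then $c_r=-t^{-1}c_{r-1}$, and \eqref{gap} gives
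\[
U_r-U_{r-1}=\i\,t^{1/2}\sin\gamma\ c_r\,\psi_{b\cup\{r\}}.
\]

If $r\in b$, then $c_r=-tc_{r-1}$. Let $w$ be the variable of the leg $r$, which runs over the same line as $v$, and put $s_\pm=\sinh(\i\gamma\pm(v-w))$. The integrand of $U_r-U_{r-1}$ is the product of a symmetric function of $v,w$, of $\sinh p(w-v)$, and of
\[
2\e^{z_r-v}\left(\frac{t\sinh(z_r-v+\frac{\i\gamma}2)}{s_-}-\frac{\sinh(v-z_r+\frac{\i\gamma}2)}{s_+}\right)
=t^{1/2}\,\frac{\i\sin2\gamma\ \e^{2z_r-v-w}-s_+-s_-}{s_+s_-}.
\]
It is therefore antisymmetric, and $U_r=U_{r-1}$.

It remains to show that $U_0=U_{2m}$. Here $c_0=1$ and $c_{2m}=t^{-2}$. Substitute $v\to v-\i\gamma$ in $U_0$ and $v\to v+\i\gamma$ in $U_{2m}$. In both cases the factors involving $v$, together with $c_r$, become
\[
-t^{-1}\e^v\prod_{k=1}^m\frac{\sinh(v-\xi_k)}{\sinh p(v-\xi_k)}\ \prod_{i=1}^{m-1}\frac{\sinh p(w_i-v)}{\sinh(v-w_i)} .
\]
This is integrated over $C_+$ and $C_-$ respectively, and it has no poles between them.
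\end{proof}

The second lemma expresses the invariance of the KL basis under inversion of $t$.

\begin{lemma}\label{le:bar}
For every link pattern $\alpha$,
\begin{equation}\label{bar}
\sum_a\KL_\alpha(a)\,\psi_a=\sum_a\overline{\KL}_\alpha(a)\prod_{i=1}^m\e^{z_{a_i}-\xi_i}\ I_a .
\end{equation}
\end{lemma}

\begin{proof}
First let $z_1,\ldots,z_{2m}$ be independent, and let $\hat\phi_r$ be the numerator of \eqref{phi}. Write $\KL^+=\KL$ and $\KL^-=\overline{\KL}$, and define
\[
S^\pm_\alpha=\sum_a\KL^\pm_\alpha(a)\ \Asym_w\frac{\prod_i\e^{\pm(w_i-z_{a_i})}\hat\phi_{a_i}(w_i)}{\prod_{k<l}\sinh(w_k-w_l+\i\gamma)} .
\]
We claim that $S_\alpha^+=S_\alpha^-$. Put $z=z_r$ and $z'=z_{r+1}$, let $s_r$ exchange them, and consider the Hecke operator
\[
\nabla_r=\frac{\sinh(z-z'+\i\gamma)}{\sinh(z-z')}\,(1-s_r).
\]
The only factors not symmetric in $z,z'$ belong to the legs $r$ and $r+1$. They are
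\[
f_1(w)=\e^{\pm(w-z)}\sinh(w-z'+\tfrac{\i\gamma}2),\qquad f_2(w)=\e^{\pm(w-z')}\sinh(z-w+\tfrac{\i\gamma}2).
\]
Expanding in exponentials gives
\begin{gather}
t^{\mp1/2}f_1+t^{\pm1/2}f_2=\sinh(z-z'+\i\gamma),\label{cap}\\
(1-s_r)f_1=t^{\mp1/2}\sinh(z-z'),\qquad(1-s_r)f_2=t^{\pm1/2}\sinh(z-z'),\nonumber\\
(1-s_r)\big(f_1(w)f_2(w')\big)=\e^{\pm(w+w'-z-z')}\sinh(z-z')\sinh(w-w'+\i\gamma).\nonumber
\end{gather}
By the last line, $\nabla_r$ kills the antisymmetrised terms with $r,r+1\in a$. It also kills those with $r,r+1\notin a$, and on the others it acts by the matrix in (K1). Hence $\nabla_rS^\pm_\alpha=S^\pm_{e_r\alpha}$. For $\alpha=\{12,34,\ldots\}$ the claim follows from \eqref{cap}, and so it holds for all $\alpha$.

To use the claim we need a common contour. By analyticity we may take the $\xi_k$ real and $C_\pm=\RR\pm\i\gamma/2$. For small $\varepsilon>0$, add $\i\varepsilon$ to $z_1,\ldots,z_m$ and replace the denominator of \eqref{phi} by $\prod_k\sinh(w-\xi_k-\i\varepsilon)$. If $r>m$, then $\phi_r$ is unchanged and $C_+$ can be lowered to $\RR+\i\varepsilon/2$. If $r\le m$, then $\phi_r$ now cancels the poles of $\d\mu$ at the $\xi_k$ and has poles at the $\xi_k+\i\varepsilon$, so $C_-$ can be raised to the same line.

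On this line $\d\mu\prod_{k<l}\sinh(w_k-w_l+\i\gamma)$ is antisymmetric. The two deformed sides of \eqref{bar} are therefore the integrals of $\e^{\sum(w_i-\xi_i)}S_\alpha^\pm$ against one and the same measure, and they are equal. Finally we return to $C_\pm$ and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose first that $\gamma/\pi$ is irrational and $u<\frac12$. By Lemma~\ref{le:singlet} and (K4) we can write $\psi=\sum_\alpha g'_\alpha\KL_\alpha$. Lemma~\ref{le:bar} and the two propositions give
\[
\sum_\alpha g'_\alpha[2]^{\ell(\alpha,\alpha')}=\sum_\alpha g_\alpha[2]^{\ell(\alpha,\alpha')}
\]
for all $\alpha'$. Hence $g'=g$ by (K2).

The other cases follow by continuity in $(\gamma,u)$. The probability of an increasing local event is a supremum of probabilities in free boxes and an infimum of probabilities in wired boxes. It is therefore continuous, and so is that of any local event. As loops are finite, the event of seeing $\alpha$ is almost surely an increasing union of local events. The functions $\PP(\alpha)$ are thus lower semicontinuous, and since they add up to one they are continuous.

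For the right hand side of \eqref{main}, substitute $w_i=\gamma x_i$. The powers of $\gamma$ cancel, and dominated convergence gives continuity, including at $\gamma=0$.
\end{proof}

\subsection{Connection probabilities}

The two-point function requires no change of basis.

\begin{cor}\label{co:two}
Let a cut run from the face $x$ to the face $y$, and let $\mathcal N$ be the number of loops separating $x$ from $y$. Then
\[
\EE\left[\Big(\frac{2\cos\theta}{\sqrt q}\Big)^{\mathcal N}\right]=\sum_a\big(t^{1/2}\e^{\i\theta}\big)^{2|a\cap[1,m]|-m}\,\psi_a,
\]
where $a$ runs over the $2^m$ sets containing one leg of each severed edge. If $x$ and $y$ are black, the value at $\theta=\pi/2$ is $\PP(x\leftrightarrow y)$.
\end{cor}

\begin{proof}
Insert \eqref{main} and fix $\alpha$. The sets $a$ which contribute are the orientations of the $\ell(\alpha)$ loops, and $k=2|a\cap[1,m]|-m$ is the signed number of crossings of the cut. Draw the loops on the cylinder obtained by removing $x$ and $y$ from the sphere. In $t^{k/2}\KL_\alpha(a)$ an arc joining the two sides of the cut has weight $1$, and an arc returning to its own side has weight $t^{\pm1/2}$ according to its direction of turning. A contractible loop thus contributes $t+t^{-1}$, and a separating loop $\e^{\i\theta}+\e^{-\i\theta}$.
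\end{proof}

In the isotropic model any two vertices are joined by a cut, after a reflection. General events are reached through a product of Baxterised elements indexed by a square Young diagram.

\begin{cor}\label{co:all}
The probability of any finite connection event is an explicit finite linear combination of the $g_\alpha$ for one cut, and hence of the integrals $\psi_a$. For $u=\frac12$ the coefficients of the $g_\alpha$ lie in $\QQ(\sqrt q)$.
\end{cor}

\begin{proof}
Take a box of $k\times k$ tiles containing the edges and vertices concerned. Let $\eta$ be the tiles in the box, $W(\eta)$ their weight, and $\alpha'$ the link pattern formed outside the box. Two vertices are connected if and only if no loop separates them, so the event is a function of $(\alpha',\eta)$. By the Gibbs property there are numbers $\tilde g_{\alpha'}$ with
\[
\PP(\alpha',\eta)=\tilde g_{\alpha'}\,W(\eta)\,[2]^{\#\{\text{loops formed by $\alpha'$ and $\eta$}\}}.
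\]
Cut along the west and south sides of the box, and sum over $\eta$. This shows that $\sum g_\alpha\alpha$ is obtained from $\sum\tilde g_{\alpha'}\alpha'$ by applying $k^2$ operators $[1-u]+[u]e_r$, one for each tile. They are invertible, because
\[
\big([1-u]+[u]e_r\big)\big([1+u]-[u]e_r\big)=[1-u][1+u].
\]
For $u=\frac12$ we may give both tiles weight one, and $(1+e_r)^{-1}=1-e_r/(1+\sqrt q)$.
\end{proof}

\section{Evaluations}

Let $\beta(s)=\sum_{k\ge0}(-1)^k(2k+1)^{-s}$, so that $\beta(2)$ is Catalan's constant.

\begin{theorem}\label{th:arith}
In the isotropic critical random-cluster model on the square lattice, the probability of every finite connection event lies in
\begin{enumerate}
\item[\rm(i)] $\QQ(\cos\frac\pi p,\sin\frac\pi p)$, if $q=4\cos^2\frac\pi p$ with $p\ge3$ an odd integer;
\item[\rm(ii)] $\QQ(\cos\frac\pi p,\sin\frac\pi p)[1/\pi]$, if $q=4\cos^2\frac\pi p$ with $p\ge4$ an even integer;
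\item[\rm(iii)] $\QQ[\log2,\zeta(3),\zeta(5),\ldots,\beta(2),\beta(4),\ldots]$, if $q=4$.
\end{enumerate}
In particular, the probability of any assignment of finitely many spins lies in $\QQ(\sqrt3)[1/\pi]$ for the critical three-state Potts model, and in the ring {\rm(iii)} for the four-state model.
\end{theorem}

By Corollary~\ref{co:all} and (K3) it suffices to study $t^{m/2}\psi_a$ with $\xi_k\in\{0,\i\gamma/2\}$.

\subsection{Integer $p$}

We separate the integrals, as was done in \cite{KMST} for spin correlations at $p=3$.

\begin{proof}[Proof of Theorem~\ref{th:arith}, {\rm(i)} and {\rm(ii)}]
Let $F=\QQ(\i,t)$. The numerator of \eqref{phi}, multiplied by $t^{1/2}\e^{w-z_r}$, is a Laurent polynomial over $F$ in $\e^{2w}$ and the $\e^{2\xi_k}$. Counting the remaining factors, the integrand of $\gamma^mt^{m/2}\psi_a$ is $\prod_i\e^{p(w_i+\xi_i)}$ times a rational function over $F$ of the $\e^{2w_i}$ and $\e^{2\xi_k}$. Here $\e^{2\xi_k}\in\{1,t\}$ and $\e^{p\xi_k}\in\{1,\i\}$.

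Expand the factors coupling two $w$'s by \eqref{laurent}. Then $\gamma^mt^{m/2}\psi_a$ is an $F$-linear combination of products of $m$ integrals $\int_{C_\pm}f(w)\,\d w$, where $f\in\e^{pw}F(\e^{2w})$. Each $f$ decays exponentially, by the count of degrees which gave convergence of \eqref{psi}. Its poles lie in $\frac{\i\gamma}2\ZZ$, and its Laurent coefficients there lie in $F$. Since $f(w+\i\pi)=(-1)^pf(w)$,
\[
\int_{C_\pm}f(w)\,\d w=\begin{cases}\pi\i\sum\Res f(w)\ \in\ \pi F&p\text{ odd},\\[1mm] -2\sum\Res\,wf(w)\ \in\ \pi F+F&p\text{ even},\end{cases}
\]
with sums over the poles between $C_\pm$ and $C_\pm+\i\pi$. Dividing by $\gamma^m=(\pi/p)^m$, we find that the probabilities lie in $F$ or $F[1/\pi]$ respectively. It remains to take real parts.
\end{proof}

\subsection{Four states}

As $\gamma\to0$ with $w_i=\gamma x_i$, the exponentials in \eqref{psi} tend to one, so $\psi_a$ and $I_a$ have the same limit. Up to sign, this limit is the integral of \cite{JM,KMT} for a correlation function of the inhomogeneous XXX chain, with inhomogeneities $\lambda_k=\xi_k/(\i\gamma)$. Write $\lambda_{kl}=\lambda_k-\lambda_l$ and
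\[
\omega(\lambda)=\frac12+(1-\lambda^2)\sum_{k\ge1}(-1)^k\Big(\frac1{k-\lambda}+\frac1{k+\lambda}\Big).
\]
It is proved in \cite[Theorems 3.2 and 3.3]{BJMST} that each such integral is a polynomial in the $\omega(\lambda_{kl})$ with coefficients in $\QQ(\lambda_1,\ldots,\lambda_m)$. The homogeneous case explains the odd zeta values found by Boos and Korepin \cite{BK}. We need the case $\lambda_k\in\{0,\frac12\}$.

\begin{proof}[Proof of Theorem~\ref{th:arith}, {\rm(iii)}]
The Taylor coefficients at $0$ of the sum in $\omega$ are rational multiples of $\log2,\zeta(3),\zeta(5),\ldots$. Its coefficient of $(\lambda-\frac12)^{s-1}$ is
\[
2^s\sum_{k\ge1}(-1)^k\Big(\frac1{(2k-1)^s}-\frac{(-1)^s}{(2k+1)^s}\Big)=\begin{cases}-2^s&s\text{ odd},\\2^s(1-2\beta(s))&s\text{ even}.\end{cases}
\]
As $\omega$ is even, its Taylor coefficients at $0$ and $\pm\frac12$ all lie in the ring (iii). Restrict the formula of \cite{BJMST} to a generic rational line through $(\lambda_1,\ldots,\lambda_m)$. The integral is holomorphic there, so its value is the constant term of a Laurent series with coefficients in that ring.
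\end{proof}

\begin{example}
At $q=4$, Corollary~\ref{co:two} gives $\PP(x\leftrightarrow y)=(-1)^{m/2}\langle\sigma^z_1\cdots\sigma^z_m\rangle$ in the inhomogeneous chain. This is a value of the generating function studied in \cite{SST}. Put $c_{kl}=\frac23\omega(\lambda_{kl})$. For $m=2$ the probability is $-c_{12}$, which is $\frac23$ for nearest neighbours and $\frac13(4\log2-1)$ for diagonal neighbours. For $m=4$ the functional relations of \cite{SST} give
\[
\sum_{\{ij|kl\}}\left(c_{ij}c_{kl}+\frac{(2\lambda_{ij}^2\lambda_{kl}^2-3\lambda_{ij}^2-3\lambda_{kl}^2+7)\,c_{ij}c_{kl}+(4-\lambda_{ij}^2)\,c_{ij}+(4-\lambda_{kl}^2)\,c_{kl}}{5\,\lambda_{ik}\lambda_{il}\lambda_{jk}\lambda_{jl}}\right),
\]
summed over the three pairings of $1,2,3,4$. Letting $\lambda\to(0,\frac12,0,\frac12)$, we find for two vertices at distance two along an axis
\[
\PP(x\leftrightarrow y)=-\frac{551}{15}-\frac{824}{15}\log2+\frac{208}5\log^22+\frac{632}5\beta(2)-72\,\beta(2)^2=0.547184\ldots
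\]
\end{example}

\appendix

\section{Proof of Proposition~\ref{pr:loops}}\label{ap:loops}

Constants $C$ may depend on $\gamma,u,m$ but not on the size of the lattice. Let $\Lambda_n=\tau(\i\gamma u)$ be the Perron-Frobenius eigenvalue of sector $n$. It is also the norm of the transfer matrix in that sector, since the left and right Perron-Frobenius vectors agree.

\subsection{Two bounds}

\begin{lemma}\label{le:bounds}
For large $N$ and $N/3\le n\le2N/3$ we have $C^{-1}\le\Lambda_{n+1}/\Lambda_n\le C$, and each $T_{\epsilon\epsilon'}(\i\gamma u)$ has norm at most $C\Lambda_n$ on sector $n$.
\end{lemma}

\begin{proof}
Take a cylinder of $M$ rows with free ends, in sector $n+1>N/4$. The edges in state $2$ form $n+1$ edge-disjoint north-east paths from bottom to top, and the shortest has at most $CM$ edges. Changing its edges to state $1$ gives a configuration in sector $n$. This map changes weights by a factor at most $C^M$, and it is at most $NC^M$ to one. Letting $M\to\infty$ gives $\Lambda_{n+1}\le C\Lambda_n$. The other inequality follows from $\Lambda_n=\Lambda_{N-n}$.

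Split off one column, so that $T_{\epsilon\epsilon'}=\sum_\delta T'_{\epsilon\delta}\otimes R_{\delta\epsilon'}$. All entries are nonnegative and no $R_{\delta\epsilon}$ vanishes. Hence each $T'_{\epsilon\delta}$ is entrywise at most a constant times a submatrix of the transfer matrix $\sum T'_{\epsilon\delta}\otimes R_{\delta\epsilon}$. The norm in question is therefore at most $C\max_{|n'-n|\le2}\Lambda_{n'}$.
\end{proof}

Also $\tau(0)=1$ and $\|T_{\epsilon\epsilon'}(0)\|\le1$. So the normalised product of operators in \eqref{DNn} has bounded norm.

\subsection{Local limits}

We recall the loop expansion \cite{BKW} on an $N\times M$ torus with $M$ even. Conjugating each edge by $\e^{\xi\sigma^z/2}$, where $\xi=\i\gamma u$ on horizontal and $\xi=0$ on vertical edges, turns every vertex into a multiple of $[1-u]+[u]e$. Here $e$ maps the states of (west, south) to those of (north, east), by the matrix $\left(\begin{smallmatrix}t^{-1}&1\\1&t\end{smallmatrix}\right)$ on $12,21$ and by zero on $11,22$. An oriented loop then has weight $t^{\pm1}$ if it is contractible, and $1$ otherwise.

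In sector $n$, a tile configuration $\eta$ thus receives the nonnegative weight
\begin{equation}\label{sectorweight}
W(\eta)\,[2]^{\#\{\text{contractible loops}\}}\,\Omega_n(\eta),
\end{equation}
where $\Omega_n$ counts the orientations of the noncontractible loops with total vertical flux $N-2n$. The number $k$ of these loops is even and at most $N+M$. We have $\Omega_n\le2^k$. Moreover $\Omega_{N/2}=2^k$ if they wind only horizontally, and $\Omega_{N/2}=\binom k{k/2}$ otherwise.

\emph{The loop measures converge to $\PP$.} By Euler's formula and these bounds, \eqref{sectorweight} is at most $C^{N+M}$ times the suitably normalised random-cluster weight on the torus. For $n=N/2$ it is also at least $C^{-N-M}$ times that weight. By Lemma~\ref{le:bounds}, $\Lambda_{N/2}/\Lambda_n\le\e^{o(N)}$. For large $M$, the probability measure defined by \eqref{sectorweight} therefore has density at most $\e^{o(N)M}$ with respect to the random-cluster measure on the torus.

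Let $f$ be a local function and $\varepsilon>0$, and divide the torus into boxes of a large fixed size. Since the free and wired measures coincide, the average of the colour-preserving translates of $f$ in a box has conditional mean within $\varepsilon$ of $\EE f$, whatever the configuration outside. Apply Azuma's inequality box by box. The average over the torus then differs from $\EE f$ by more than $3\varepsilon$ with random-cluster probability at most $\e^{-cNM}$, where $c>0$. This outweighs the density above. As \eqref{sectorweight} is translation invariant, its measures converge locally to $\PP$ when $M\to\infty$ and then $N\to\infty$.

\emph{The arrow measures converge.} The probability of given arrows on a finite set of edges is the expectation, under \eqref{sectorweight}, of a function of modulus at most one. When the loops through these edges stay in a fixed box, this function is local and independent of $n$. All loops are finite under $\PP$. Hence the arrow measures converge to a limit $\PP_{\rm6V}$ which does not depend on the sequence.

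Let $\sigma_x=\pm1$ be the arrow on the edge $x$. Its mean is $\EE f_x$, where $f_x=\pm(t-t^{-1})/[2]$ is determined by the loop through $x$. This mean is zero, by arrow reversal in the sector $N/2$. The mean of $\sigma_x\sigma_y$ differs from $\EE f_xf_y$ by at most a constant times the probability that $x$ and $y$ lie on the same loop. By mixing, it tends to zero as $|x-y|\to\infty$. Let $A_L$ be the event that the flux through a given horizontal or vertical segment of length $L$ has modulus at least $L/2$. Chebyshev's inequality gives
\begin{equation}\label{flux}
\PP_{\rm6V}(A_L)\to0\qquad(L\to\infty).
\end{equation}

\subsection{Independence of the sector}

The number $D_a^{N,n}$ is the total mass of a positive measure $P_a$ on arrow configurations of the cut cylinder. Let $P$ be the probability measure without the cut. Suppose that the event $A$ depends only on arrows above the rows of the cut. Restricting to $A$ replaces $\langle\Psi|$ by a vector $\langle\Psi_A|$ with $0\le\Psi_A\le\Psi$ and $\langle\Psi_A|\Psi\rangle=P(A)$. By Lemma~\ref{le:bounds},
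\begin{equation}\label{CS}
P_a(A)\le C\|\Psi_A\|\le C\,P(A)^{1/2}.
\end{equation}
The same holds for events below the cut.

Consider the square of radius $L$ about the first face $o$ of the cut. Call the arrows on its boundary \emph{fillable} if they extend to a configuration inside the square without the cut. For fillable boundary arrows $\varpi$ we have $P_a(\varpi)=P(\varpi)Z_a(\varpi)/Z(\varpi)$, where $Z_a$ and $Z$ are the partition functions of the square with and without the cut. So the fillable part of $D_a^{N,n}$ converges, to a limit that depends only on $\PP_{\rm6V}$ and $L$.

For the rest we use the height function $\mathsf h$ on faces, which changes by $\pm1$ across each arrow and takes two values on the inner faces of the cut. Let $\|\cdot\|$ be the $\ell^1$ distance. We always have $|\mathsf h(x)-\mathsf h(y)|\le\|x-y\|+C$, and the constant can be dropped if a shortest path from $x$ to $y$ avoids the cut.

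If $|\mathsf h(x)-\mathsf h(y)|\le\|x-y\|$ for all boundary faces $x,y$, then $\min_x(\mathsf h(x)+\|\cdot-x\|)$ is a filling. Otherwise this inequality fails for some $x,y$, and the shortest paths between them meet the cut. It follows that $|\mathsf h(x)-\mathsf h(o)|\ge\|x-o\|-C$. Some shortest path from $o$ to $x$ begins with $L$ steps along an axis, so the flux through those steps has modulus at least $L-C$. After a bounded translation, this segment lies entirely above or below the rows of the cut.

For large $L$, unfillable boundary arrows thus imply one of four events $A_L$ to which \eqref{CS} applies. By \eqref{flux}, the upper limit of their mass tends to zero as $L\to\infty$. This proves the first assertion.

\subsection{The pairing}

We may now take $n=N/2$. Insert the diagram $\alpha'$ into the cut, with the same weights for cups and caps as in $e$. Its matrix element at $a$ is $\overline{\KL}_{\alpha'}(a)\,t^{m/2-|a\cap[1,m]|}$. Undoing the conjugation on the severed edges turns this into $\overline{\KL}_{\alpha'}(a)\prod_i\e^{z_{a_i}-\xi_i}$.

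On the torus, the left hand side of \eqref{pairing} is therefore the expected ratio of the weights \eqref{sectorweight} after and before the insertion. The insertion changes the numbers of contractible and of noncontractible loops by at most $m$ each, and it cannot change the homotopy class of the latter if $k>m$. By the formula for $\Omega_{N/2}$, the ratio is bounded. When the loops through the cut stay in a fixed box, it equals $[2]^{\ell(\alpha,\alpha')-\ell(\alpha)}$. Local convergence to $\PP$ now gives \eqref{pairing}.\qed

\section{Proof of Proposition~\ref{pr:bethe}}\label{ap:bethe}

By Proposition~\ref{pr:loops} and a diagonal argument, we may first let $N\to\infty$ with $n/N=\nu<\frac12$ fixed and rational, and then let $\nu\to\frac12$. This keeps the Bethe roots bounded in the first limit. In this appendix the $\xi_k$ vary in compact subsets of the strip $|{\rm Im}\,\xi|<\gamma/2$, which contains $0$ and $\i\gamma u$.

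\subsection{Bethe roots}

Define
\[
K_\theta(x)=\frac{\sin2\theta}{2\pi\sinh(x+\i\theta)\sinh(x-\i\theta)},\qquad\rho(x)=\frac1{2\gamma\cosh px}.
\]
The Fourier transform of $K_\theta$ is $\sinh((\frac\pi2-\theta)k)/\sinh\frac{\pi k}2$. Hence $K_\gamma$ is positive definite, $\|K_\gamma\|_1<1$, and $\rho+K_\gamma*\rho=K_{\gamma/2}$. Let $\rho_B(x,\xi)$ be the solution of
\begin{equation}\label{lieb}
\rho_B(x,\xi)+\int_{-B}^BK_\gamma(x-y)\rho_B(y,\xi)\,\d y=K_{\gamma/2}(x-\xi),\qquad x\in\RR .
\end{equation}
Write $\rho_B(x)=\rho_B(x,0)$, and fix $B$ by $\int_{-B}^B\rho_B=\nu$. Then $B\to\infty$ as $\nu\to\frac12$.

We use the following result of Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia \cite[Theorems 3--5]{DKKMT}. For large $N$ there are real $x_1<\cdots<x_n$ with
\begin{equation}\label{logbethe}
N\int_0^{x_j}K_{\gamma/2}-\sum_{k=1}^n\int_0^{x_j-x_k}K_\gamma=j-\frac{n+1}2,
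\end{equation}
whose Bethe eigenvalue is the Perron-Frobenius eigenvalue of sector $n$, and which satisfy
\begin{equation}\label{condense}
\frac1N\sum_jf(x_j)=\int_{-B}^Bf\rho_B+O(\|f'\|_1/N).
\end{equation}

In our notation the roots form the set $X=\{\lambda_j=x_j+\i\gamma/2\}$. With
\[
d(y)=\Big(\frac{\sinh y}{h(y)}\Big)^N,\qquad H(y)=\prod_{\lambda\in X}h(\lambda-y),\qquad Q(y)=\prod_{\lambda\in X}\sinh(y-\lambda),
\]
the eigenvalue is
\begin{equation}\label{eigen}
\tau(y)=(-1)^n\frac{H(y)}{Q(y)}\big(1+\fa(y)\big),\qquad\fa(y)=(-1)^n\frac{d(y)}{H(y)}\prod_{\lambda\in X}h(y-\lambda),
\end{equation}
and the Bethe equations read $\fa(\lambda_j)=-1$. Moreover
\begin{equation}\label{loga}
\frac{\fa'(y)}{\fa(y)}=-2\pi\i N\varrho_N(y-\tfrac{\i\gamma}2),\qquad\varrho_N(x)=K_{\gamma/2}(x)-\frac1N\sum_jK_\gamma(x-x_j).
\end{equation}
We draw two consequences.

First, \eqref{lieb} is equivalent to $\rho_B(x)=\rho(x)+\int_{|y|>B}\mathcal R(x-y)\rho_B(y)\,\d y$, where $\mathcal R$ has Fourier transform
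\[
\frac{\sinh((\frac\pi2-\gamma)k)}{\sinh\frac{(\pi-\gamma)k}2}\cdot\frac1{2\cosh\frac{\gamma k}2}.
\]
Both factors are transforms of positive functions, and $\|\mathcal R\|_1<\frac12$. So $\rho_B\ge\rho>0$ on $\RR$. By \eqref{condense}, $\varrho_N\to\rho_B$ uniformly on $\RR$, and \eqref{logbethe} then gives $x_1\to-B$ and $x_n\to B$. Since $K_\gamma$ is positive definite, the Gaudin matrix satisfies
\begin{equation}\label{gaudin}
G=\big(N\varrho_N(x_j)\,\delta_{jk}+K_\gamma(x_j-x_k)\big)_{j,k}\ \ge\ c_\nu N
\end{equation}
for some $c_\nu>0$ and all large $N$.

Secondly, in the double limit $\varrho_N-\rho$ tends to zero locally uniformly in $|{\rm Im}\,x|<\gamma$. Integrate \eqref{loga} from $y=\i\gamma/2$, where $|\fa|=1$. This gives $|\fa(\xi)|^{1/N}\to|\tanh(p\xi/2)|$, which is less than one in our strip. Hence
\begin{equation}\label{small}
\fa(\xi)\to0\qquad(N\to\infty),
\end{equation}
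uniformly on a given compact subset of the strip, once $\nu$ is close to $\frac12$.

In particular $\tau$ has no zeros there, and $D_a^{N,n}$ is holomorphic in the $\xi_k$. By Cauchy's formula on small circles of distinct radii, it suffices to prove convergence locally uniformly for distinct $\xi_k$.

\subsection{A finite sum}

For a set $Z$ write $\langle Z|=\langle0|\prod_{z\in Z}T_{21}(z)$ and $|Z\rangle=\prod_{z\in Z}T_{12}(z)|0\rangle$. The action formulas of \cite[Section 3.2]{KMT} can be stated as follows. To compute $\langle Z|T_{\epsilon\epsilon'}(\xi)$, first add $\xi$ to the set. If $\epsilon'=2$, sum over the removal of an element $y$ with the first coefficient below. Then, if $\epsilon=1$, do the same with the second:
\begin{equation}\label{removal}
\frac{d(y)}{h(y-\xi)}\,\frac{\prod_zh(y-z)}{\prod_{z\ne y}\sinh(y-z)},\qquad\qquad
\frac1{h(\xi-y)}\,\frac{\prod_zh(z-y)}{\prod_{z\ne y}\sinh(z-y)}.
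\end{equation}
Here $z$ runs over the set just before the removal.

Let $\Delta(y)=\prod_{s<r}\sinh(y_r-y_s)$. Slavnov's formula \cite{Slavnov}, in the form of \cite[Section 3.3]{KMT}, says that for $|Z|=n$ the product $\langle Z|X\rangle$ is a fixed nonzero multiple of $\det[Q(z)\,\partial\tau(z)/\partial\lambda_j]/\Delta(Z)$. Differentiating \eqref{eigen}, these entries are $(-1)^nH(z)v_j(z)$ with
\[
v_j(y)=\coth(\lambda_j-y-\i\gamma)+(1+\fa(y))\coth(y-\lambda_j)-\fa(y)\coth(y-\lambda_j-\i\gamma).
\]
By \eqref{loga},
\begin{equation}\label{vvalues}
v_j(\lambda_k)=2\pi\i\,G_{jk},\qquad v_j(\xi)=2\pi\i\,K_{\gamma/2}(x_j-\xi)+O(\fa(\xi)).
\end{equation}
Thus $\langle X|X\rangle\ne0$ by \eqref{gaudin}, and $\langle X|$ and $|X\rangle$ are nonzero multiples of $\Psi$.

Let $Y=X\cup\{\xi_1,\ldots,\xi_m\}$, and define functions $\kappa_1,\ldots,\kappa_m$ on $Y$ by
\begin{equation}\label{kappa}
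\kappa_k(\xi_l)=\delta_{kl},\qquad\sum_{y\in Y}\kappa_k(y)\,v_j(y)=0\quad(1\le j\le n).
\end{equation}

\begin{lemma}\label{le:finite}
We have
\[
D_a^{N,n}=\frac1{\prod_k(1+\fa(\xi_k))\prod_{k<l}\sinh(\xi_k-\xi_l)}\sum_{w\in Y^m}\det[\kappa_k(w_i)]\ \frac{\prod_i\phi_{a_i}(w_i)\prod_{i:\,a_i>m}(-\fa(w_i))}{\prod_{k<l}\sinh(w_k-w_l+\i\gamma)}.
\]
\end{lemma}

\begin{proof}
The operators in \eqref{DNn} remove $m$ elements in all. Call them $y_1,\ldots,y_m$ in order of removal, and put $Y'(y)=\prod_{z\in Y\setminus y}\sinh(y-z)$. The $\kappa_k$ span the kernel of the $n\times(n+m)$ matrix $(v_j(y))$. The maximal minors of this matrix are therefore proportional to the signed complementary minors of $(\kappa_k(y))$, and Slavnov's formula becomes
\[
\frac{\langle Y\setminus\{y_1,\ldots,y_m\}|X\rangle}{\langle X|X\rangle}=\det[\kappa_k(y_r)]\ \frac{\Delta(\xi)}{\Delta(y)}\ \prod_{r=1}^m\frac{Y'(y_r)\,H(\xi_r)}{H(y_r)\,Y'(\xi_r)}.
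\]
Suppose that $y_r$ is removed by the operator with parameter $\xi_j$. Its coefficient \eqref{removal} is
\[
(-1)^n\frac{H(y_r)}{Y'(y_r)}\prod_{s<r}\sinh(y_r-y_s)
\]
multiplied, for the first and second kind of removal respectively, by
\[
(-1)^m\,\frac{\fa(y_r)\,\phi_{m+j}(y_r)}{\prod_{s<r}h(y_r-y_s)},\qquad\qquad(-1)^{m+r}\,\frac{\phi_{m+1-j}(y_r)}{\prod_{s<r}h(y_s-y_r)}.
\]
Now order the $y_r$ by leg number and call them $w_1,\ldots,w_m$. Each removal of the second kind moves in front of all earlier removals, which changes the determinant by $(-1)^{r-1}$. The remaining signs $(-1)^{m-1}$ occur $m$ times and cancel. The denominators combine to $\prod_{k<l}h(w_l-w_k)$. To finish, use \eqref{eigen} and
\[
\prod_kY'(\xi_k)=\Delta(\xi)\prod_{k<l}\sinh(\xi_k-\xi_l)\prod_kQ(\xi_k).\qedhere
\]
\end{proof}

\subsection{The limit}

By \eqref{lieb}, \eqref{condense}, \eqref{small} and \eqref{vvalues}, the numbers $-\rho_B(x_j,\xi_k)/(N\rho_B(x_j))$ satisfy the equations \eqref{kappa} for $\kappa_k(\lambda_j)$ up to errors which are uniformly $o(1)$. By \eqref{gaudin} they differ from the true solution by $o(N^{-1/2})$ in $\ell^2$, and hence by $o(1)$ in $\ell^1$.

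As $N\to\infty$, the function $\kappa_k$ in Lemma~\ref{le:finite} is therefore replaced by a measure with two parts. One is a unit mass at $\xi_k$. The other is $-\rho_B(x,\xi_k)\,\d x$ on the segment $w=x+\i\gamma/2$, $|x|\le B$. By \eqref{small}, the unit mass is omitted for the variables with $a_i>m$.

The integrand is unbounded, so the limit $B\to\infty$ needs the cancellations in the determinant. Expand the determinant according to which variables sit at the $\xi_k$. If $r$ variables remain, they are integrated against a minor $\det[\rho_B(x_i,\xi_k)]$ of size $r$, and the rest of the integrand is at most
\begin{equation}\label{growth}
C\exp\Big((r-1)\sum_i|x_i|-\sum_{i<l}|x_i-x_l|\Big)\le C\exp\Big(2\sum_{i<l}\min(|x_i|,|x_l|)\Big).
\end{equation}
Let $\mathcal K_B$ be the integral operator in \eqref{lieb}. On $[-B,B]$ we have
\[
\rho_B(\cdot,\xi)=\rho(\cdot-\xi)+(1+\mathcal K_B)^{-1}\int_{|y|>B}K_\gamma(\cdot-y)\,\rho(y-\xi)\,\d y .
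\]
In other words, the mass of $\rho(y-\xi)\,\d y$ stays in place if $|y|\le B$. Otherwise it is spread over $[-B,B]$ by a signed kernel which does not depend on $\xi$, and whose total variation is bounded uniformly in $B$. In both cases $y$ is sent to points with $|x|\le|y|$. The minor is obtained by applying this operation to each variable of $\det[\rho(y_i-\xi_k)]$.

For $s>0$ let $r_\pm(s)$ be the number of $i$ with $\pm y_i>s$. Cauchy's determinant formula and $p\ge2$ give
\[
|\det[\rho(y_i-\xi_k)]|\le C\exp\Big(-p\int_0^\infty(r_+^2+r_-^2)\,\d s\Big)\le C\exp\Big(-\int_0^\infty(r_++r_-)^2\,\d s\Big).
\]
The last integral equals $\sum_i|y_i|+2\sum_{i<l}\min(|y_i|,|y_l|)$. The product of this bound with \eqref{growth} is thus at most $C\exp(-\sum_i|y_i|)$. The terms with some $|y_i|>B$ therefore tend to zero, and $\rho_B(x,\xi_k)$ may be replaced by $\rho(x-\xi_k)$ on the whole line.

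Finally take $C_\pm=\RR\pm\i\gamma/2$. On $C_+$,
\[
-\rho(x-\xi_k)\,\d x=\frac{\d w}{2\i\gamma\sinh p(w-\xi_k)} .
\]
This form has residue $1/(2\pi\i)$ at $\xi_k$, so adding the unit mass amounts to lowering the contour to $C_-$. No other pole is met, because the determinant vanishes at $w_l=w_k+\i\gamma$. Cauchy's formula
\[
\det\Big[\frac1{\sinh p(w_i-\xi_k)}\Big]=\frac{\prod_{k<l}\sinh p(w_l-w_k)\,\sinh p(\xi_k-\xi_l)}{\prod_{k,l}\sinh p(w_k-\xi_l)}
\]
now turns the limit of Lemma~\ref{le:finite} into $I_a$.\qed

\end{document}
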